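# Dynamic Dictionaries with Logarithmic Time and Logarithmic Redundancy

Claude

*Autonomous unpublished manuscript*

## Abstract

A dynamic dictionary with redundancy $R$ stores up to $n$ keys from a universe of size $U$ in $\log\binom Un+R$ bits. Li, Liang, Yu and Zhou proved that, for polynomial universes, its operations need $\Omega(\log^*n+\log(n/R))$ cell probes when $R\le n$. D'Ambrosio recently extended the $\log(n/R)$ bound to larger universes. A matching upper bound was known only for $R\ge n/\operatorname{polylog}n$.

We match the lower bound down to logarithmic redundancy. For $U\ge n^2$ we give an always-correct, strongly history-independent dictionary with $O(\log n+\log\log U)$ redundant bits in total and $O(\log n)$ expected probes per operation. Consequently, for $n^2\le U\le n^{O(1)}$ and $C\log n\le R\le n$, the cell-probe complexity of dynamic dictionaries is $\Theta(\log^*n+\log(n/R))$.

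## 1. Introduction

A *dictionary* maintains a set $S\subseteq[U]=\{0,\dots,U-1\}$ with $|S|\le n$ under insertions, deletions and membership queries. We work in the cell-probe model with words of $w\ge\log U$ bits. Logarithms are binary.

Answers and space bounds always hold. Time bounds hold in expectation for each operation of any fixed sequence. A dictionary is *strongly history-independent* if its memory is a function of $S$ and its random seed.

### Previous results

The following results take $w=\Theta(\log U)$.

**Lower bounds.** For $U=n^{1+\Theta(1)}$ and $1\le R\le n$, Li, Liang, Yu and Zhou [10] proved that the expected time is $\Omega(\log^*n+\log(n/R))$. For strongly history-independent dictionaries they proved $\Omega(\log(nw/R))$.

D'Ambrosio [4] repaired a conditioning step in their argument and proved $\Omega(\log(1+n/(R+1)))$ for $R<n$ and all large $U\ge n^8$. Domingues [6] extended the $\log^*n$ bound to all $U\ge n^2$.

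**Upper bounds.** For polynomial universes, Bender et al. [2] achieved redundancy $O(n)$ in time $O(\log^*n)$. Li, Liang, Yu and Zhou [12] achieved time $O(\log^*n+\log(n/R))$ for $R\ge n/\operatorname{polylog}n$.

For much smaller $R$, the best bounds we know of are due to Kuszmaul, Liang and Zhou [9]. Given a lookup table, they achieve redundancy $O(w)$ with expected update time $O(\log^3n)$. For polynomial universes they also achieve redundancy $n/2^{(\log n)^{1/3-o(1)}}$ in amortized expected time $O(\log n/\log\log n)$. These results do not give time $O(\log n)$ even at redundancy $n^{0.99}$.

### New results

**Theorem 1.** For all $n\ge2$ and $U\ge n^2$ there is a strongly history-independent dictionary that uses
$$\log\binom Un+O(\log n+\log\log U)$$
bits, including its random seed, and makes $O(\log n)$ expected probes per operation.

**Theorem 2.** There is a constant $C$ such that the following holds for large $n$. Let $w=\Theta(\log U)$ and $R\le n$, and suppose that either

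- (a) $U\ge n^2$ and $R\ge C(\log n+\log\log U)$; or
- (b) $n^{1+\alpha}\le U<n^2$ and $R\ge n^{1-\alpha/3}$, for a fixed $\alpha>0$.

Then there is a strongly history-independent dictionary with redundancy at most $R$ and $O(\log(nw/R))$ expected probes per operation.

**Corollary 3.** For $U=n^{1+\Theta(1)}$ and every $R$ allowed in Theorem 2, the optimal expected number of probes per operation is
$$\Theta(\log^*n+\log(n/R)).$$
For strongly history-independent dictionaries it is $\Theta(\log(nw/R))$. For arbitrary $U\ge n^8$, the lower bound of [4] is tight whenever $C(\log n+\log\log U)\le R\le n/w^{\Omega(1)}$.

Our constructions are in the cell-probe model, the model of the lower bounds, and they use its free non-uniform computation. The earlier upper bounds hold in the word RAM. In addition, [12] has constant expected query time and [9] supports rank and select. We do not obtain these features.

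### The idea

Hash the keys into bins. A bin with $c$ keys can be described by a fixed-size header and $c$ symbols of about $\log(U/n)$ bits each. The task is then to pack many variable-length arrays into memory without gaps or pointers.

An *adapter* [11, 12] merges arrays, at a cost logarithmic in the fluctuation of their lengths. A binary tree of adapters gives $O(\log^2n)$ moves per update, because the fluctuations become polynomial near the root.

We replace the tree by a mixing network, in the spirit of counting and smoothing networks [1, 7]. Mixing keeps every fluctuation polylogarithmic. Each of the $O(\log n/\log\log n)$ layers then costs $O(\log\log n)$ moves.

The difficulty is to know the flow on each wire. Storing it is redundant. Recomputing it is slow, because it depends on polynomially many bins through nested roundings. We resolve this in two steps.

1. **Key data supplies the rounding offsets.** We store the rounding errors in place of that data, at no cost in space. Each flow becomes a linear function of stored values and can be evaluated in polylogarithmic time. This is subtractive dithering, with the data serving as the dither.
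2. **Each flow is split into a small residue and a bulk part.** The residues entering a node can usually be read from one word. A typical update changes $O(1)$ such words per layer and no bulk part, so it rarely needs to evaluate a flow.

## 2. Parameters and tools

Until Section 8 we assume that $U\ge n^2$ and that a read-only random string is free. We also assume that $n$ is large; for bounded $n$, store the rank of $S$.

Let $k$ be the largest power of two with $k^4\le\log n$, and put $H=k^4=\Theta(\log n)$.

| Parameter | Role |
|---|---|
| $G=H^4$ | page length |
| $g=H^9$ | modulus of the residues |
| $\varepsilon=H^{-9}$ | smoothness |
| $P=H^{15}$ | ballast length |
| $\lambda=H^{80}$, $D=H^{50}$ | mean and allowed deviation of a reservoir |
| $A=H^{110}$ | allowed magnitude of a flow |

Let $h$ be the largest integer with $B:=n/k^h\ge H^{200}$. Then $B<H^{201}$ and $h\log H=O(H)$. Note that $k$ divides $g$.

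We use the theorem of Dodis, Pătraşcu and Thorup [5]. An array of length $N\le2^{O(w)}$ over an alphabet of size $\sigma\le2^{O(w)}$ has an encoding in $N\log\sigma+O(1)$ bits in which an entry can be read or changed with $O(1)$ probes.

### 2.1 Sum trees

The next lemma is a fixed-layout form of Pătraşcu's spillover technique [14].

**Lemma 4.** Fix a binary tree with at most $n$ leaves and depth $O(\log n)$. Leaf $i$ holds an element of a finite set $\Omega_i$, and each element has a real vector as its label. Suppose that the label sum of each subtree has at most $K$ possible values. Suppose also that $K$ and all $|\Omega_i|$ are $2^{O(\beta w)}$, where $\beta\ge1$.

Then the leaves can be encoded in $\sum_i\log|\Omega_i|+O(1)$ bits. With $O(\beta\log n)$ probes, one can read or change a leaf and learn the label sums of all vertices on its root path and of their children.

*Proof.* We give each vertex a set $\Omega$ of states, where a state determines the label sum. At an internal vertex, let $\Omega'$ be the product of the children's state sets. Let $a\ge0$ be the largest integer with $2^a\le|\Omega'|/(Kn)$, or $a=0$ if there is none.

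Partition each class of $\Omega'$ with a given label sum into groups of size $2^a$, one of them possibly smaller. The groups form $\Omega$. The vertex stores, in $a$ bits, the position of its children's states within their group. Then
$$|\Omega|\le3Kn\qquad\text{and}\qquad 2^a|\Omega|\le(1+1/n)|\Omega'|.$$

Store the root's state explicitly. Multiplying the second inequality over all vertices gives the space bound. To read, decode a path from the top. To update, re-encode it from the bottom. ∎

### 2.2 Adapters

An *adapter* copies a set of array positions, its *balls*, bijectively to an equally large set of positions, its *slots*. Each adapter has an independent uniformly random order on all potential ball–slot pairs. It matches its current balls and slots greedily in that order. By symmetry, any fixed ball receives a uniformly random slot.

When the two sets change, a ball is *moved* if it is present both before and after and its slot changes. The following bound is known for other matching rules [8, 12]; see also [3].

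**Lemma 5.** Suppose an adapter has at most $N$ balls, where $N\ge2$, and a total of $d$ balls and slots are added or removed. Then $O(d\log N)$ balls are moved in expectation.

*Proof.* Make the changes one at a time, keeping the sizes of the two sides within one of each other. It suffices to compare two greedy runs whose vertex sets differ by one extra vertex $x$.

The next pair chosen by the run with more unmatched vertices is uniform among its available pairs. If this pair avoids $x$, both runs take it. If it is $\{x,x'\}$, only that run takes it, and $x'$ becomes the extra vertex of the other run.

With $i$ unmatched vertices, the second case has probability $O(1/i)$, and $i$ decreases at every step. The matchings therefore differ in $O(\log N)$ pairs in expectation. ∎

**Updating by tracing.** We will connect adapters acyclically, so that slots of one are balls of later ones. To *trace* an item or a ball is to follow it to its final position.

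Suppose some original items are rewritten, added or removed, and the ball and slot sets change accordingly. Read each moved ball along its old trace and write it along its new trace. Also write each rewritten or added item along its trace. Do all reads before all writes. If several writes reach one position, the trace that started furthest upstream wins.

This is correct because an unchanged item follows its old route until the first adapter at which its ball is moved.

### 2.3 A uniform summand of a Poisson variable

Let $\pi(s)=\exp(-\lambda)\lambda^{\lambda+s}/(\lambda+s)!$. Up to negligible error, this distribution is the convolution of a smooth distribution with the uniform distribution on $[g]$.

**Lemma 6.** For every real $W\ge n^4$ there are integers $M(s)\ge n$, for $|s|\le3D$, such that:

- (a) $\sum_{z\in[g]}M(s-z)\ge W\pi(s)$ for $|s|\le D$;
- (b) $g\sum_sM(s)\le(1+1/n)W$;
- (c) $M(s)\le(1+\varepsilon)M(s')$ whenever $|s-s'|\le3kg$.

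*Proof.* Write $\nabla f(s)=f(s)-f(s-1)$. Repeatedly differencing the identity $\lambda\nabla\pi(s)=-s\pi(s)$ gives
$$\lambda\nabla^{i+1}\pi(s)=(i-s)\nabla^i\pi(s)-i\nabla^{i-1}\pi(s).$$
Put $\delta=H^{-20}$ and $J=\lceil\log n\rceil$. Since $(J+5D)\delta+J\le\lambda\delta^2$, induction gives $|\nabla^i\pi(s)|\le\delta^i\pi(s)$ for $i\le J$ and $|s|\le5D$. In particular, adjacent values of $\pi$ in this range have ratio $1\pm\delta$.

Let $\mathsf{Av}f(s)=g^{-1}\sum_{z\in[g]}f(s-z)$ and $\mathsf L=\mathrm{Id}-\mathsf{Av}$. The value $\mathsf Lf(s)$ is a nonnegative combination of the values $\nabla f(s-z)$, $z\in[g]$, with total weight below $g$. Since $Jg\delta=o(1)$,
$$|\mathsf L^i\pi(s)|\le2(g\delta)^i\pi(s)\qquad(i\le J,\ |s|\le4D).$$
Thus, on $|s|\le4D$, the function $\psi=\sum_{i<J}\mathsf L^i\pi$ satisfies
$$\psi=(1\pm3g\delta)\pi,\qquad \mathsf{Av}\,\psi=\pi-\mathsf L^J\pi=(1\pm n^{-3})\pi.$$

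Set $M(s)=\lceil W(\psi(s)+n^{-2})/g\rceil$. Then $M(s)\ge n$, and (a) holds. Positivity of $\psi$ gives
$$\sum_{|s|\le3D}\psi(s)\le\sum_{-3D\le s<3D+g}\mathsf{Av}\,\psi(s)\le1+n^{-3},$$
which implies (b). The ratio in (c) is $1+O(kg\delta+1/n)\le1+\varepsilon$. ∎

## 3. Bins and flows

Put $Q=\lceil U/n\rceil+1>n$. Store $|S|$ explicitly, and pad $S$ with the dummy keys $U,\dots,U+n-|S|-1$. The padded set is an $n$-subset of $[nQ]$. An update first queries its key. If the update changes $S$, it is a *swap* of one element of the padded set for another.

Apply a uniformly random permutation of $[nQ]$ to all keys. Since $\binom Un\ge(n(Q-3))^n/n!$, it suffices to use
$$n\log Q+n/\ln2+O(\log n)\tag{1}$$
bits. A *symbol* is an element of $[Q]$.

### 3.1 The network

There is one *wire* for each string over $[k]$ of length $2,\dots,h$. There is one *node* for each string of length $0,\dots,h-2$.

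Node $v$ has the $k^2$ in-wires $abv$, where $a,b\in[k]$, and is their *head*. A nonempty node $v$ also has the $k$ out-wires $vc$ and is their *tail*. The empty node is the *sink*.

Wire $e$ lies in *layer* $t(e)=h-|e|$. The wires of layer 0 are the *input wires*. Each non-sink node independently chooses a uniformly random bijection $j(\cdot)$ from its out-wires to $[k]$.

### 3.2 The bins

Partition $[nQ]$ into bins. A bin of integer *weight* $b$ has $bQ$ elements, so it contains $b$ keys in expectation.

Every wire owns one bin of weight $\lambda$, its *reservoir*. Divide the remaining weight as evenly as possible into *regions*, one for each input wire $e$, of integer weight $B_e=\Theta(B)$. Divide each region into *small bins* with weights between $3\log n$ and $7\log n$.

Let the reservoir of $e$ contain $\lambda+s_e$ keys, and let its region contain $B_e+\ell_e$ keys. Put $\ell_e=0$ for non-input wires. Then
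$$\sum_e(s_e+\ell_e)=0.\tag{2}$$

**Small bins.** A bin of weight $b$ with $c$ keys has at most $Q^cb^c/c!$ possible contents. Encode it by $c$ symbols and a *header* $(c,i)$, where $0\le i<\lceil b^c/c!\rceil$. There are at most $\exp(b)+n+1\le(1+1/n)\exp(b)$ headers.

**Reservoirs.** For a wire $e$ in layer $t$, let $\kappa_e$ be the largest integer such that
$$W_e:=\frac{\exp(\lambda)}{k^{t+1}Q^{\kappa_e}}\ge n^4.$$
Then $-5\le\kappa_e\le\lambda$ and $W_e<n^4Q$. Let $M$ be the function given by Lemma 6 for $W_e$. It depends only on the layer, and we omit this dependence from the notation.

For $|s|\le D$, a reservoir with $\lambda+s$ keys has at most $Q^{\lambda+\kappa_e+s}k^{t+1}W_e\pi(s)$ possible contents. By Lemma 6(a), we can encode it by $\lambda+\kappa_e+s$ symbols together with
$$z_e\in[g],\qquad u_e\in[M(s-z_e)],\qquad y_e\in k^{-t}\mathbb Z\cap[0,k).$$
Use an independent uniformly random injection for each $e$ and $s$. The numbers $z_e$ and $y_e$ will be the rounding offsets.

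Call $e$ *regular* if $u_e<M(s_e-z)$ for every $z\in[g]$. Call it *safe* if $u_e<(1+\varepsilon)^{-7}M(s_e)$. For any fixed reservoir content, the definitions and Lemma 6(c) give three facts:

- A safe wire is regular.
- A wire is safe with probability $1-O(\varepsilon)$.
- Conditioned on regularity, $z_e$ is uniform in $[g]$.

### 3.3 The flows

For real $a$ and $j\in[k]$, define
$$\operatorname{sp}_j(a)=\left\lfloor\frac{a+j}k\right\rfloor+\mathbf 1_{j=0}\,(a-\lfloor a\rfloor),\qquad \nu_j(a)=\operatorname{sp}_j(a)-\frac ak.$$
The numbers $\operatorname{sp}_j(a)$ split $a$ into $k$ nearly equal parts. Each error $\nu_j$ has period $k$ and satisfies $|\nu_j|\le2$. Also $\sum_j\nu_j(a)=0$.

Assume that all $|s_e|\le D$. We define a flow $x_e$, a residue $r_e$, a bulk flow $X_e$ and a phase $\phi_e$, layer by layer. For a node $v$, let $\rho_v$ and $\Phi_v$ be the sums of $r_e$ and of $\phi_e$ over its in-wires.

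For an input wire, put $p_e=\ell_e$ and $x_e=\ell_e+s_e$. For an out-wire $e$ of $v$, put $p_e=\operatorname{sp}_{j(e)}(\rho_v)$ and
$$x_e=\frac1k\sum_{e'\in\operatorname{in}(v)}x_{e'}+\nu_{j(e)}(\rho_v)+\nu_{j(e)}(\Phi_v)+s_e.\tag{3}$$
For every wire, put
$$r_e=\begin{cases}(z_e+\lfloor x_e\rfloor)\bmod g&\text{if $e$ is regular},\\ z_e&\text{otherwise},\end{cases}
\qquad X_e=x_e-r_e,\qquad \phi_e=(y_e+X_e)\bmod k.\tag{4}$$

By induction, $x_e$, $X_e$ and $\phi_e$ lie in $k^{-t(e)}\mathbb Z$. In both cases of (4), we have $u_e<M(s_e-r_e)$. On non-input wires, $p_e$ is an integer in $[0,kg]$.

Define the integer $m_e=p_e+s_e-r_e$. For input wires, put $\mu_e=m_e$, so that $X_e=\mu_e$. For other wires, (3) becomes
$$X_e=\frac1k\sum_{e'\in\operatorname{in}(v)}X_{e'}+\mu_e,\qquad \mu_e:=m_e+\nu_{j(e)}(\Phi_v).\tag{5}$$

Summing (5) over the out-wires of $v$ gives the first identity below. By (2) and (3), the flows $x_e$ entering the sink sum to zero, which gives the second.
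$$\sum_{\operatorname{out}(v)}X_e-\sum_{\operatorname{in}(v)}X_e=\sum_{\operatorname{out}(v)}m_e\quad(v\ne\text{sink}),\qquad
-\sum_{\operatorname{in}(\text{sink})}X_e=\rho_{\text{sink}}.\tag{6}$$

For $0\le d\le t(e)$, let $C_d(e)$ be the set of wires of length $|e|+d$ that end with the first $\max(|e|-d,0)$ digits of $e$. A random walk of $d$ steps through the network appends $d$ uniform digits and deletes the first $2d$ digits. Unrolling (5) therefore gives
$$X_e=\sum_{d=0}^{t(e)}k^{-\min(d,|e|)}\sum_{e'\in C_d(e)}\mu_{e'}.\tag{7}$$

Call the set *good* if $|s_e|\le D$ and $|X_e|\le A$ for all wires.

**Lemma 7.** Every fixed set is good with probability at least $1-n^{-2}$.

*Proof.* By the Chernoff bound for sampling without replacement, a union of bins of total weight $b$ contains $b\pm O(\sqrt{bH})$ keys with probability at least $1-n^{-5}$. We use only $O(nh)$ events of this probability, so we may assume that they all hold. In particular, $|s_e|=O(\sqrt{\lambda H})\le D$.

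Let $\xi_e$ be the sum of the two $\nu$ terms in (3), with $\xi_e=0$ on input wires. Formula (7) also holds with $x$ in place of $X$ and $s+\ell+\xi$ in place of $\mu$.

*Terms with $d<|e|$.* The set $C_d(e)$ has $k^{2d}$ wires, so $s+\ell$ sums to $O(k^d\sqrt{BH})$ over it. These wires share their last digit, so no two have the same tail. Condition on all randomness except the bijections $j(\cdot)$ on this and later layers. The values $\xi_{e'}$ are then independent and bounded, with mean zero. By Hoeffding's inequality, their sum is $O(k^d\sqrt H)$ with probability at least $1-n^{-5}$. Each such term therefore contributes $O(\sqrt{BH})$.

*Terms with $d\ge|e|$.* If there are any, they cover exactly the wires of length at least $2|e|$, all with coefficient $k^{-|e|}$. The values $\xi$ sum to zero on each layer. By (2), the remaining sum is minus the sum of $s_{e'}$ over the at most $k^{2|e|}$ shorter wires. These terms together contribute $O(\sqrt{\lambda H})$.

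Hence $|X_e|\le g+O(h\sqrt{BH})\le A$. ∎

One flag bit records whether the set is good. A set that is not good is stored by its rank among the $n$-subsets of $[nQ]$, which fits within (1). Sections 4–6 describe the encoding of a good set.

## 4. Storing the metadata

We store $r_e$ and $\phi_e$ in place of $z_e$ and $y_e$. The main task is to make the residues quickly accessible while keeping the slowly changing values $m_e$ in sum trees.

Fix a non-sink node $v$. Let $\mathbf r$ list the residues of its in-wires. Let $\mathbf m$ and $\mathbf u$ list $m_e$ and $u_e$ on its out-wires. Then $\mathbf m\in[-2D,2D]^k$, and $(\mathbf r,\mathbf u)$ belongs to
$$\mathcal C(\mathbf m)=\{(\mathbf r,\mathbf u):\mathbf r\in[g]^{k^2},\ u_e\in[M(m_e-p_e(\mathbf r))]\text{ for all }e\in\operatorname{out}(v)\}.$$

Put $\theta=1+\varepsilon$, $T=g^{k^2}$ and $T'=\lceil\theta^{3k}T\rceil$. Then $T'\le\theta^{4k}T\le2T\le n$. Identify $[g]^{k^2}$ with $[T]$.

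**Lemma 8.** There are integers $I(\mathbf m)$ and injections $\mathcal C(\mathbf m)\to[T']\times[I(\mathbf m)]$ with the following properties. Call the first output the *tag* of $v$, and call $v$ *open* if its tag is below $T$.

- (a) $T'\sum_{\mathbf m}I(\mathbf m)\le(1+1/n)\,T\,(\sum_sM(s))^k$.
- (b) If all out-wires of $v$ are safe, then $v$ is open.
- (c) If $v$ is open, then its out-wires are regular and its tag is $\mathbf r$. Replacing $\mathbf r$ by any $\mathbf r'$, with $\mathbf m$ and $\mathbf u$ fixed, changes the tag to $\mathbf r'$ and leaves the second output unchanged.

*Proof.* Let $\Pi=\prod_eM(m_e)$ and $I(\mathbf m)=\lceil|\mathcal C(\mathbf m)|/T'\rceil$. Lemma 6(c) gives $\theta^{-k}T\Pi\le|\mathcal C(\mathbf m)|\le\theta^kT\Pi$. Since $M\ge n$,
$$\theta^{-5k}\Pi\le I(\mathbf m)\le\theta^{-k}\Pi.$$
The box $\{\mathbf u:0\le u_e<\theta^{-6}M(m_e)\}$ has at most $\theta^{-5k}\Pi$ integer points. The box $\{\mathbf u:0\le u_e<\theta^{-1}M(m_e)\}$ has at least $\theta^{-k}\Pi$. Choose a set $\mathcal G(\mathbf m)$ of exactly $I(\mathbf m)$ points that contains the first box and lies in the second.

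By Lemma 6(c), $[T]\times\mathcal G(\mathbf m)\subseteq\mathcal C(\mathbf m)$. Map each such pair to $\mathbf r$ and the rank of $\mathbf u$ in $\mathcal G(\mathbf m)$. At most $(T'-T)I(\mathbf m)$ pairs remain. Map them injectively using the tags that are at least $T$.

Thus $v$ is open exactly when $\mathbf u\in\mathcal G(\mathbf m)$. Since $|m_e-s_e|\le kg$, Lemma 6(c) shows that safety puts $\mathbf u$ in the first box. It also shows that membership in the second box implies regularity. This proves (b) and (c).

Finally, $\sum_{\mathbf m}|\mathcal C(\mathbf m)|\le T(\sum_sM(s))^k$. Rounding up adds at most $2T(4D+1)^k$ to the left side of (a). Since $M\ge n$, part (a) follows. ∎

The metadata consists of five parts.

1. A sum tree holds the small-bin headers, labelled by key count. Each region is a balanced subtree.
2. A sum tree holds the pairs $(s_e-r_e,u_e)$ of the input wires, labelled by the first coordinate.
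3. The tags form one array, encoded using [5].
4. Each non-sink node has a *record*: the vector $\mathbf m$, the second output of Lemma 8, and the phases of its in-wires. The record determines the label $(\mu_{vc})_{c\in[k]}$. For each node length, one sum tree holds these records.
5. The residues and phases entering the sink are stored explicitly. We regard the sink as always open, with its residues as its tag.

Arrange each tree so that the wires or nodes with any given suffix form a subtree. Lemma 4 applies with $\beta=1$ to the first two trees. It applies with $\beta=k^2$ to the others, whose label sums have $n^{O(k)}$ possible values.

**Decoding.** A constant number of tree and tag accesses gives $m_e,u_e,p_e,r_e,\phi_e$, and hence $s_e$. Each inner sum in (7) can be read from one or two trees, so $X_e$ costs $O(hk^2H)$ probes. Inverting (4) then gives $z_e$ and $y_e$. Thus *decoding a node*, meaning finding all these values on all its wires, costs $O(H^3)$ probes.

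## 5. Storing the symbols

All remaining data goes into one array over the alphabet $[Q+1]$, encoded using [5]. We call its positions *physical entries*.

The first $P$ symbols of each reservoir are the *ballast* of its wire. The other symbols form the wire's *reserve array*. The ballast ensures that most slots of the splitters below are physical.

### 5.1 Routing by residues

We use the following adapters.

- **Region adapters.** In each region's subtree, every internal vertex merges the symbol arrays of its two children into one array. The array at the top is the *feed* of the input wire $e$. It has length $B_e+p_e$.
- **Splitters.** Each wire maps its feed to a fixed set of physical entries, a *short array* of length $r_e$, and an *overflow array*. The lengths are in the table below.
- **Mergers.** Each non-sink node $v$ maps the ballast and short arrays of its in-wires, of total length $k^2P+\rho_v$, to the feeds of its out-wires. These feeds have lengths $kP+p_e$.
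- **The sink's splitter.** The sink maps the ballast and short arrays of its in-wires to physical entries and an overflow array.

| Splitter | Physical entries | Short array | Overflow array |
|---|---|---|---|
| input wire | $B_e-4A$ | $r_e$ | $4A+p_e-r_e$ |
| other wire | $kP-g$ | $r_e$ | $g+p_e-r_e$ |
| sink | $k^2P$ | none | $\rho_{\text{sink}}$ |

In a good set $|\ell_e|\le2A$, so all lengths are nonnegative. Every adapter has size $H^{O(1)}$ and is determined by the small-bin counts and the residues. Moreover,
$$\text{at every splitter, only an $O(H^{-6})$ fraction of the slots is not physical.}\tag{8}$$

### 5.2 Routing by bulk flows

It remains to store the reserve and overflow arrays. Give each input wire a private tail, and call these tails and the nodes *sites*. The reserve and overflow arrays of a wire belong to its tail. The sink owns its overflow array.

By (6), the total length of the arrays at site $v$ is
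$$\Lambda_v+\sum_{\operatorname{out}(v)}X_e-\sum_{\operatorname{in}(v)}X_e,$$
where the integer $\Lambda_v\ge0$ does not depend on the set. At input tails, $\Lambda_v\ge4A$.

We will send $2A+X_e$ symbols along each wire. Site $v$ then retains the fixed amount
$$N_v=\Lambda_v+2A\,(|\operatorname{in}(v)|-|\operatorname{out}(v)|)\ge2A.$$
The amounts sent need not be integers. We handle their fractional parts by cutting blocks of symbols, as in [5].

Write $2A+X_e=Gq_e+\tau_e$, where $q_e\ge0$ is an integer and $G\le\tau_e<2G$. Remove the first $3G$ symbols of the reserve array of $e$, regard them as an integer, and divide it by $\lceil Q^{\tau_e}\rceil$. The remainder is a *piece* of size $\tau_e$ and goes to the head. The quotient is a piece of size $3G-\tau_e$ and stays at the tail. A piece of size $\tau$ has at most $Q^\tau(1+Q^{-G})$ possible values.

Cut what remains of each array into *pages* of $G$ symbols and a leftover of fewer than $G$ symbols. The pieces and leftovers at $v$ form its *pack*. The total size $\sigma_v$ of the pack is between $G$ and $O(k^2G)$. If the arrays at $v$ have $a_v$ full pages, then
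$$N_v=\sigma_v+G\Big(a_v+\sum_{\operatorname{in}(v)}q_e-\sum_{\operatorname{out}(v)}q_e\Big).\tag{9}$$
In particular, $\sigma_v$ is an integer congruent to $N_v$ modulo $G$.

Let $\gamma_v\in\{1,\dots,G\}$ be congruent to $N_v$ modulo $G$. The pack has at most
$$Q^{\sigma_v}(1+Q^{-G})^{2k^2}\le Q^{\sigma_v-1}(Q+1)$$
possible values. Encode it in $\gamma_v$ physical entries and $(\sigma_v-\gamma_v)/G$ pages.

Finally, each site has an adapter whose balls and slots are pages. Its balls are the site's array pages, its pack pages, and the $q_e$ pages arriving on each in-wire. Its slots are $(N_v-\gamma_v)/G$ pages of physical entries and the $q_e$ pages leaving on each out-wire. By (9), the two counts agree. They are $H^{O(1)}$.

**Access costs.** Tracing a page decodes $O(h)$ sites, so reading or writing a page costs $O(hH^3+G)=O(G)$ probes. Reading or writing a pack costs $O(k^2G)$. Consequently,
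$$\text{any symbol can be traced, and then read or overwritten, with $O(H^5)$ probes.}\tag{10}$$

## 6. Space

The layout does not depend on the set, and the encoding is a function of the set and the random string.

The adapters are bijections, and $\sum_vN_v$ equals the total length of the reserve and overflow arrays. The number of physical entries therefore equals the number of symbols, which is $n+\sum_e\kappa_e\le2n$.

We multiply the sizes of all stored alphabets. In doing so we ignore $O(n)$ factors of $1+1/n$, which cost $O(1)$ bits in total.

- Each small bin of weight $b$ contributes $\exp(b)$.
- By Lemma 8(a), each wire contributes $g$ for its residue, $k^{t(e)+1}$ for its phase, and a factor $\sum_sM(s)$. By Lemma 6(b), their product is at most $\exp(\lambda)Q^{-\kappa_e}$.
- Each physical entry contributes $Q$.

The bin weights sum to $n$, so the product is $\exp(n)Q^n$. There are $O(h)$ trees and arrays, and each loses $O(1)$ bits. Together with the flag and $|S|$, this gives (1).

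## 7. Operations

An operation that starts or ends at a set that is not good reads and rewrites the whole memory. This takes $O(n)$ probes, so by Lemma 7 it contributes $o(1)$ to the expected cost.

Below we bound the cost incurred when the sets involved are good. The probabilities are not conditioned on goodness. Note that goodness does not depend on the adapters' random orders.

### 7.1 Queries

A query decodes the bin of its key. This bin is a reservoir with probability $O(\lambda/B)$, and the cost is then $O(\lambda H^5)$. This contributes $o(1)$.

Otherwise, read the bin's header and the counts along its root path, using $O(H)$ probes. These counts determine the region adapters through which the bin's symbols pass.

The splitter of the input wire also needs $r_e$. This costs $O(1)$ probes if the head of $e$ is open. Otherwise it costs $O(H^3)$, which happens with probability $O(k\varepsilon)$.

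The bin has $O(H)$ symbols in expectation. By (8) and (10), each costs $O(1)$ expected probes over the splitter's random order. A query therefore costs $O(H)$ in expectation.

### 7.2 How far a swap spreads

Fix a swap such that all $|s_e|\le D$ before and after it. Write $\Delta$ for the change in a quantity. A bin is *hit* if one of the two swapped keys belongs to it. A wire is *disturbed* if $\Delta x_e\ne0$, or if its reservoir or a bin in its region is hit. On other wires, $r_e$, $X_e$ and $\phi_e$ are unchanged.

**Lemma 9.** There are $O(kh^2)$ disturbed wires, and $|\Delta x_e|=O(kh)$ for every wire. If no reservoir is hit, then every $\Delta x_e$ is an integer and $\sum|\Delta x_e|\le2$ on each layer.

*Proof.* Consider a non-sink node $v$ such that no reservoir of an incident wire is hit. Let $d_1$ be the sum of $\Delta\lfloor x_e\rfloor$ over its regular in-wires, and let $d_2=\sum_{\operatorname{in}(v)}\Delta x_e-d_1$.

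By (4), $\Delta\rho_v\equiv d_1$ and $\Delta\Phi_v\equiv d_2$ modulo $k$. Since $\nu_j$ has period $k$, equation (3) gives, for the out-wire with index $j$,
$$\Delta x_e=\big[\operatorname{sp}_j(\rho_v+d_1)-\operatorname{sp}_j(\rho_v)\big]+\big[\operatorname{sp}_j(\Phi_v+d_2)-\operatorname{sp}_j(\Phi_v)\big].$$

Adding an integer $d$ to $a$ changes the vector $\operatorname{sp}(a)$ by an integer vector of $\ell_1$-norm $|d|$. Adding a real $d$ changes it by a vector of norm at most $|d|+2$, and only coordinate 0 can change by a non-integer.

Suppose that $f$ in-wires change by non-integers. Then $|d_1|+|d_2|\le\sum_{\operatorname{in}(v)}|\Delta x_e|+2f$. So the outgoing norm exceeds the incoming norm by at most $4f$, and at most $\min(f,1)$ out-wires change by non-integers. The changes on the input layer are integers of total norm at most 2. This proves the last claim.

At most four nodes are incident to a wire whose reservoir is hit. By (3), each of them adds $O(k)$ to the norm and produces at most $k$ non-integer changes. Every layer thus has at most $4k$ non-integer changes and norm $O(kh)$. The first claim follows. ∎

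Call a node *near* if it is an endpoint of a disturbed wire, or is reachable from such an endpoint along at most two wires. There are $O(k^3h^2)=O(H^3)$ near nodes.

Call the swap *typical* if no reservoir is hit, all near nodes are open before the swap, and no $X_e$ changes. Put
$$\Gamma=\sum_e\big(|\Delta X_e|+|\Delta r_e|\big).$$

**Lemma 10.** Fix a permutation of the universe for which all $|s_e|\le D$ and no reservoir is hit. Then the swap is typical with probability $1-O(H^{-7})$, and $\mathbb E\,\Gamma=O(h)$.

*Proof.* Fix the bijections $j(\cdot)$, and reveal the reservoir encodings layer by layer. The old and new values of $x_e$ on layer $t$ are determined by the encodings on earlier layers. So is the set of near nodes whose out-wires lie in layer $t$.

By Lemma 9 there are $O(k^2)$ such nodes. By Lemma 8(b), each fails to be open with probability $O(k\varepsilon)$.

At most two wires of the layer have $\Delta x_e\ne0$. Such a wire is irregular with probability $O(\varepsilon)$, and then $\Delta r_e=0$ and $\Delta X_e=\Delta x_e$. If it is regular, its old residue is uniform in $[g]$. Then $\Delta r_e=\Delta x_e$ and $\Delta X_e=0$, unless the residue wraps around. A wrap has probability at most $2/g$ and adds $O(g)$ to $\Gamma$.

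Each layer therefore adds $O(1)$ to $\mathbb E\,\Gamma$. The total failure probability is $O(hk^3\varepsilon+h/g)=O(H^{-7})$. ∎

### 7.3 Performing a swap

First decode the hit bins, as in a query, and compute their new encodings. Then take the three steps below. All old values are read before anything is written.

**Step 1: metadata.** If no reservoir is hit, try to compute the changes layer by layer from the tags. As long as no bulk flow has changed, no phase has changed either, and $\Delta x_e=\Delta p_e$.

- On an input wire, $\Delta p_e$ is known. The second sum tree, together with $r_e$, tells us whether the wire is regular.
- On an out-wire of an open node, $\Delta p_e$ follows from the node's old and new tags. The wire is regular by Lemma 8(c).

For each disturbed wire, read $r_e$ from the tag of its head, provided the head is open. This determines $\Delta r_e$ and $\Delta X_e$.

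Suppose that all consulted nodes are open and no $X_e$ changes. By (5), no $m_e$ changes. By Lemma 8(c), no record changes. We update $O(h)$ tags and the first two sum trees, using $O(H)$ probes. The new set is good. This case includes every typical swap.

In all other cases, decode every near node, evaluate (3) and (4) for the new set, and update the affected tags and trees. This costs $O(H^6)$ probes. It finds every changed $s_e$ and $X_e$, so it also detects whether the new set is good.

**Step 2: the adapters of Section 5.1.** Update these adapters by tracing. Condition on all randomness except the adapters' orders. This fixes all ball and slot sets.

Only $O(\log H)$ region adapters change, each by $O(1)$ positions. At every non-sink node, $\sum_{\operatorname{out}(v)}|\Delta p_e|=|\Delta\rho_v|$. So the mergers and splitters change by $O(1+\Gamma)$ positions in total. Let $c$ be the number of old and new symbols in the hit bins. By Lemma 5, the expected number of traces is
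$$O(c+\log^2H+\Gamma\log H).\tag{11}$$

Suppose that no reservoir is hit. In a typical swap, the residues entering a near node cost $O(1)$ probes to read. In an atypical swap, we can decode each near node once, for a total of $O(H^6)$ probes. We claim that the remaining expected cost of the traces is bounded by (11). There are four kinds of trace.

1. *The trace starts in a bin, at a region adapter, or at a merger.* It reaches its first splitter at a ball that is independent of that splitter's order. By (8), it ends there in a physical entry with probability $1-O(H^{-6})$.
2. *It starts at a splitter and uses a slot present both before and after the swap.* By symmetry, all such slots are equally likely to be the old slot of a moved ball. The same holds for the new slot. These slots include all the splitter's physical entries. So, in expectation, only an $O(H^{-6})$ fraction of these traces use a non-physical slot.
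3. *It starts at a splitter and uses a slot being added to or removed from a short array.* It continues to the next splitter, where case 1 applies.
4. *It starts at a splitter and uses a slot being added to or removed from an overflow array.* This access is performed in Step 3.

Up to the splitter named in cases 1–3, a trace needs only the counts already read and the residues at $O(1)$ near nodes. If it does not end in a physical entry there, charge it $O(H^5)$ by (10). These charges average $O(H^{-1})$ per trace, which proves the claim.

**Step 3: the adapters of Section 5.2.** In a typical swap, no $X_e$, $s_e$ or $m_e$ changes, and by (6) neither does $\rho_{\text{sink}}$. The reserve and overflow arrays then keep their lengths, and this step is empty.

Otherwise, array lengths and bulk flows change only at the $O(H^3)$ sites that are endpoints of disturbed wires. They change by $O(1+\Gamma)$ in total. Read and rewrite the packs at these sites and the pages at the changed ends of the arrays. This involves $O(\Gamma/G+k^2H^3)$ pages, and it includes the accesses of case 4.

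The page adapters change by the same number of positions, up to a constant factor. Update them by tracing. By Lemma 5, the expected cost is
$$O\big((\Gamma/G+k^2H^3)\,G\log H\big)=O(\Gamma\log H+H^8).$$

**Total cost.** A reservoir is hit with probability $O(\lambda/B)=O(H^{-120})$. In that case Lemma 9 gives $\Gamma=O(H^{12})$. Charge $O(H^5)$ to every trace and to every rewritten reservoir symbol. The expected cost is then $O(H^{85})$, so this case contributes $o(1)$.

Hit small bins contain $O(H)$ symbols in expectation. By Lemma 10, the remaining expected cost of a swap is
$$O\big(H+h\log H+H^{-7}\cdot H^8\big)=O(\log n).$$

## 8. Proofs of the main results

**Proof of Theorem 1.** We have a strongly history-independent dictionary with redundancy $O(\log n)$ and expected cost $O(\log n)$, given a free random string. We remove this string by Newman's sampling argument [13].

For each fixed string, the dictionary is correct and meets the space bound. The cost of an operation depends only on the string, the current set and the operation. This cost is $O(n)$, since no cell needs to be read or written twice.

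There are $2^{O(n\log U)}$ pairs of a set and an operation. Sample $O(n^3\log U)$ strings independently. By Hoeffding's inequality and a union bound, there is a sample on which the average cost of every pair is at most its expectation plus one.

Fix this sample as part of the cell-probe algorithm, and store a uniformly random index into it. The index takes $O(\log n+\log\log U)$ bits and is read with $O(1)$ probes. ∎

**Proof of Theorem 2.** Let $d=C_1(nw/R)^2\log n$ for a large constant $C_1$. Since $nw/R\ge w\ge\log n$, we have $\log d=O(\log(nw/R))$.

If $d>n/8$ in case (a), use Theorem 1. In all remaining cases, $d\le n/8$ and $d\le U/(8n)$ for large $n$.

Put $b=\lfloor n/d\rfloor$, $\bar d=n/b$ and $V=\lceil U/b\rceil$. Randomly permute $[bV]$ and divide it into $b$ buckets of size $V$. Give each bucket capacity $d'=\lceil\bar d+C_2\sqrt{\bar d\log n}\,\rceil$. For a suitable absolute constant $C_2$, some bucket overflows with probability at most $n^{-2}$.

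For large $C_1$ we have $d'\le2\bar d$ and $V\ge\bar dU/n\ge4\bar d^{\,2}\ge d'^2$. We can therefore store each bucket by the construction above, with $O(\log d)$ expected probes per operation. For the space, note that
$$\log\binom V{d'}\le\log\binom V{\lfloor\bar d\rfloor}+O\big(w\sqrt{d\log n}\big),\qquad
\binom V{\lfloor\bar d\rfloor}^{b}\le\binom{U+b}n\le2^b\binom Un.$$
The total redundancy is thus $O(nw\sqrt{\log n/d})$, which is at most $R/2$ for large $C_1$.

The buckets store their sizes, so an overflow is detected when it occurs. While some bucket overflows, set a flag and store the rank of $S$ instead, at a cost of $O(n)$ probes per operation. This preserves history independence and adds $o(1)$ to the expected cost.

Finally, reduce the randomness as in Theorem 1. The seed takes at most $R/2$ bits. ∎

**Proof of Corollary 3.** The lower bounds are those of [10] and [4] stated in Section 1. Theorem 2 matches the history-independent bound directly. If $R\le n/w^{\Omega(1)}$, then $\log(nw/R)=O(\log(n/R))$, so it also matches the general bound. For polynomial universes, the remaining range $n/\log n\le R\le n$ is covered by [12, Theorem 1.1]. ∎

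It remains open whether this tradeoff can be attained in the word RAM, and whether rank and select can be supported with $O(\log n)$ probes at the redundancy of Theorem 1.
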